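\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Critical Phenomena in Relativistic Stars:\\ Infinitely Many Black-Hole Thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simulations of colliding neutron stars indicate that an unstable spherical star separates collapse from survival, and that the lifetime of nearly-critical solutions has a periodic fine structure. We show that such a fine structure can decide the outcome itself. For the spherically symmetric Einstein--Euler equations, with a specially constructed causal equation of state, we consider velocity perturbations of amplitude $P$ of a static star with exactly one unstable radial mode. We prove that small $P>0$ leads to a black hole with type-I scaling, while for $P<0$ collapse and dispersal alternate infinitely many times as $P\to0$. This happens for an open set of perturbations, so that no hypersurface differentiable at the star separates the two outcomes. We also derive the scaling law of the escape time. It contains a term periodic in $\ln|P|$, whose frequency is twice the product of the critical exponent and the frequency of the first overtone.
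\end{abstract}

\section{Motivation and introduction}

Since the work of Choptuik~\cite{Chop}, the threshold of black-hole formation has been pictured as a hypersurface in the space of initial data. A family of data with parameter $P$ crosses it at an isolated value $P^\star$, and nearby solutions approach a critical solution with one unstable mode. In the ``type-I'' case this solution is static or periodic, and is followed for a time $-\gamma\ln|P-P^\star|+\mathrm{const}$, where $1/\gamma$ is the growth rate of the mode (see~\cite{Rev} for a review).

Type-I behaviour in head-on collisions of neutron stars was found by Jin and Suen~\cite{JS}. Kellermann, Rezzolla and Radice~\cite{KRR} then gave numerical evidence that the critical solution is a perturbed Tolman--Oppenheimer--Volkoff (TOV) star on the unstable branch. The same identification has been made in simulations of single stars~\cite{RRK,NC,BM}. The lifetimes measured in~\cite{KRR} also oscillate in $\ln|P-P^\star|$, a feature previously known for scalar fields~\cite{Gun,HP}. Noble and Choptuik~\cite{NC} saw a similar modulation and suggested that it reflects the pulsation of the critical star. All these works describe a single transition along each family. On the mathematical side, the unstable radial modes of TOV stars were counted in~\cite{HLR,HL}, and nonlinear instability was proved for a hard-phase fluid in~\cite{HM}. These theorems do not determine the final state.

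More intricate thresholds have been seen numerically in anti-de Sitter space~\cite{BR}, where a boundary reflects the matter, and inside the critical surface of five-dimensional vacuum gravity~\cite{SC}. In flat-space field theories, energy exchange with an internal mode produces ``resonance windows'' for kinks~\cite{CSW} and for vacuum bubbles~\cite{CMS}. For Hamiltonian systems with two degrees of freedom, the corresponding mechanism is the scattering along a saddle-centre loop, analysed in~\cite{Ler,MHO,Rag}.

In this paper we carry that mechanism over to the full spherically symmetric Einstein--Euler equations for an isolated star. We prove a scaling law with a periodic fine structure, and we show that a family through an unstable TOV star can have infinitely many critical values. To our knowledge, this is the first proof of infinitely many transitions between collapse and dispersal along one family of asymptotically flat data. We do not treat collisions or the $\Gamma=2$ gas of~\cite{KRR}. Our stars are weakly relativistic, and their equation of state (EOS) is designed so that two unstable stars are joined by an exact solution.

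Section~\ref{sec:setup} introduces the EOS, the equations and the initial data. Section~\ref{sec:results} states and proves the results, and section~\ref{sec:concl} discusses their scope. Three appendices contain the estimates for the partial differential equations. The speed of light and Newton's constant are set to one, and subscripts $t,r,z$ denote partial derivatives.

\section{Mathematical setup and initial models}\label{sec:setup}

We first construct the fluid and its exact solutions, and then turn to their perturbations.

\subsection{Equation of state}

Let $\Phi$ be a smooth odd function with $|\Phi'|\le1$, such that $\Phi(\xi)=-\sin\xi\cos\xi$ for $|\xi|\le3\pi/4$, $\Phi>0$ for $\xi>\pi/2$, and $\Phi=1/2$ for $\xi\ge\pi$. Let $\chi(a)\ge a$ be smooth and nondecreasing, constant near $a=0$, and equal to $a$ for $a\ge1/2$. For small $d>0$ put $a_1=(1+\pi d/2)^{-1}$, $a_2=(1-\pi d/2)^{-1}$ and
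\begin{equation}
\Pi(a)=\frac{1+d\,\Phi(\xi)}{\chi(a)^2},\qquad \xi=\frac{a-1}{ad},\qquad
G(a)^2=2\int_{a_1}^a\big(\Pi(a')-a'^{-2}\big)\,\mathrm{d}a'.
\end{equation}
Then $\Pi>0$ and $\Pi'\le0$. The integral is positive except for double zeros at $a_1$ and $a_2$. We take for $G$ the smooth root that equals $d\cos\xi$ on $[a_1,a_2]$, and we define
\begin{equation}
\gamma_i=1/|G'(a_i)|=a_i^2 .
\end{equation}

The function $G^2-2/a$ has derivative $2\Pi$, so it is bounded, increasing and concave. For small $\mu>0$, the small root $b(a)$ of
\begin{equation}\label{eq:b}
(1-2b)^2=1+\mu\,(G^2-2/a)
\end{equation}
is therefore decreasing and convex. Moreover $b$, $ab'$ and $a^2b''$ are $O(\mu)$ uniformly in $a$. The EOS relates the total energy density $\rho$, the rest-mass density $n$ and an entropy variable $\sigma\in[0,1]$ through
\begin{equation}\label{eq:eos}
\rho=\frac{3\mu}{4\pi a^3},\qquad n=\rho\left(\frac{1-\sigma b(a)}{1-\sigma b(\infty)}\right)^3 .
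\end{equation}
With $D=1-\sigma(b-ab')$, the pressure $p=n(\partial\rho/\partial n)_\sigma-\rho$ and the sound speed are given by
\begin{equation}
\frac p\rho=-\frac{\sigma ab'}{D},\qquad
c_s^2=\frac{\sigma\,[a^2b''(1-\sigma b)-2ab'D]}{3D^2}.
\end{equation}
For $\sigma>0$ both quantities are positive and $O(\mu)$ at all densities, so the fluid is causal. At fixed $n$, $\rho$ increases with $\sigma$, so the temperature is positive. At low density the fluid approaches an ideal gas with adiabatic index $4/3$. As $\mu,d\to0$, the index at $a_1$ and $a_2$ tends to $1$.

\subsection{Field equations and exact solutions}

We use comoving coordinates, with $0\le r\le1$, $z=r^2$ and
\begin{equation}
\mathrm{d}s^2=-\mu^{-1}N^2\mathrm{d}t^2+B^2\mathrm{d}r^2+R^2\mathrm{d}\Omega^2,\qquad N|_{r=1}=1 .
\end{equation}
The unknown is the density, expressed as $a(t,z)$ by~\eqref{eq:eos}. The entropy and the rest mass of each shell are conserved, and we fix them by
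\begin{equation}
\sigma=1-z,\qquad BR^2=r^2Y^{-3},\qquad Y=(1-\sigma b(a))/a .
\end{equation}
Put $\hat\rho=3a^{-3}$, $\hat p=\hat\rho\,p/\rho$ and $\theta=-3Y_t/(NY)$. In the form of Misner and Sharp~\cite{MS}, with velocity $\sqrt\mu\,U$ and mass function $\mu m$, the Einstein--Euler equations are
\begin{gather}
R_r=WB,\qquad (R^2U)_r=\theta R^2R_r,\qquad m_r=\hat\rho R^2R_r,\label{eq:con1}\\
W^2=1+\mu\,(U^2-2m/R),\qquad N_r/N=-p_r/(\rho+p),\label{eq:con2}\\
R_t=NU,\qquad m_t=-\hat pR^2NU,\qquad U_t=\frac{WN_r}{\mu B}-N\Big(\frac m{R^2}+\hat pR\Big).\label{eq:evo}
\end{gather}
The pressure vanishes at $r=1$. The star therefore matches, without a surface layer, to a Schwarzschild exterior of constant mass
\begin{equation}
M=\mu\,m|_{r=1}=:\mu+\mu^2\En .
\end{equation}

The following solutions belong to the uniform-density class of Thompson and Whitrow~\cite{TW} and Bondi~\cite{Bon}. That solutions of this kind admit an entropy-dependent EOS is known from work on the Stephani metrics~\cite{KQS,CF}.

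\begin{lemma}\label{lem:exact}
Let $a=\bar a(t)$ solve $\bar a_t=\pm G(\bar a)$. Then
\[
N=\rho/(\rho+p),\quad R=r/Y,\quad B=1/Y,\quad U=R\,\bar a_t/\bar a,\quad m=R^3/\bar a^3
\]
solve~\eqref{eq:con1}--\eqref{eq:evo}, with $W>0$, surface radius $\bar a$ and $\En=0$.
\end{lemma}

\begin{proof}
The EOS gives $N=-a\,\partial_aY/Y$, so $\theta=3\bar a_t/\bar a$ and $R_t=NU$. The equations for $U_r$, $m_r$, $N_r$ and $m_t$ follow by substitution. Write $Y=Y_0+Y_1z$, with $Y_0=(1-b)/\bar a$ and $Y_1=b/\bar a$. Then $W=R_r/B=(Y_0-Y_1z)/Y>0$ and $1-W^2=4Y_0Y_1R^2$. By~\eqref{eq:b}, the equation for $W^2$ reduces to $\bar a_t^2=G^2$.

Differentiating $R_r=WB$ in time gives $W_t=UN_r/B$. The time derivative of the equation for $W^2$ is then $U$ times the last equation in~\eqref{eq:evo}. That equation thus holds where $U\neq0$, and elsewhere by continuity along the orbits.
\end{proof}

Writing $w=(a,a_t)$, we obtain two TOV stars $w_1=(a_1,0)$ and $w_2=(a_2,0)$ of the same mass $\mu$. They are joined by one orbit in each direction. A further orbit leaves $w_1$ inwards, and another leaves $w_2$ outwards. We denote any of these orbits by $\bar w(t)$.

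\subsection{Reduction to a wave equation}

The sound speed vanishes at the surface. Following an idea used by Makino~\cite{Mak}, we treat this degeneracy as the origin of an auxiliary space. We regard functions of $z$ as functions on the unit sphere $\mathbb S^6\subset\mathbb R^3\times\mathbb R^4$, where $z$ is the squared length of the first component. On such functions the Laplacian is
\begin{equation}
\Delta=4z(1-z)\partial_z^2+(6-14z)\partial_z ,
\end{equation}
with simple eigenvalues $-2j(2j+5)$, $j\ge0$. Let $H^k$ be the Sobolev space of these functions, and let $X^k=H^k\times H^{k-1}$, with norm $\|\cdot\|_k$. We work in $X^9$, where solutions are classical and free of shocks.

\begin{lemma}\label{lem:wave}
Near any compact part of the solutions of lemma~\ref{lem:exact}, the system~\eqref{eq:con1}--\eqref{eq:evo} is equivalent to
\begin{equation}\label{eq:wave}
a_{tt}=A[w]\,\Delta a+F[w],\qquad A>0 .
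\end{equation}
The maps $A,F:X^k\to H^{k-1}$ and $\En:X^k\to\mathbb R$ are smooth for $k\ge6$, even in $a_t$, and smooth in $\mu$ up to $\mu=0$. The equation is locally solvable in $X^9$, and solutions bounded in $X^9$ depend continuously on their data in $X^7$. On bounded time intervals, solutions starting near $\bar w$ exist and satisfy
\begin{equation}\label{eq:stab}
\|w(t)-\bar w(t)\|_9\le C\|w(0)-\bar w(0)\|_9 .
\end{equation}
\end{lemma}

The proof is given in appendix~\ref{app:A}. We also show there that, at $\mu=0$, the $j$-th harmonic of a linear perturbation of $\bar a$ obeys
\begin{equation}\label{eq:newt}
f_{tt}+\Omega_j^2(\bar a)f=0,\qquad
\Omega_j^2=\tfrac13j(2j+5)\,(2\Pi/a-\Pi')-(GG')' .
\end{equation}

\subsection{Radial modes and initial data}

Write the linearization of~\eqref{eq:wave} at $w_i$ as $f_{tt}=-\mathcal Lf$, or in first-order form as $w_t=Lw$. The next lemma is proved in appendix~\ref{app:B}.

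\begin{lemma}\label{lem:modes}
For small $d$ and $\mu$, $\mathcal L$ has a complete set of eigenfunctions with simple, real, nonzero eigenvalues, each continuous in $\mu$. Exactly one eigenvalue is negative. It equals $-\gamma_i^{-2}$, and its eigenfunction is constant. On the closed span of the other modes, the overtones, $e^{Lt}$ is bounded in $X^7$ and in $X^9$, uniformly in $t$ and $\mu$.
\end{lemma}

Near $w_i$ we decompose $w=(\alpha,\alpha_t)+v$, where $\alpha$ is independent of $z$ and $v$ lies in the span of the overtones. Let $g=\pm G$, with the sign chosen so that $g'(a_i)>0$. We define
\begin{equation}
x=\alpha_t+g(\alpha),\qquad y=\alpha_t-g(\alpha),\qquad h=\tfrac12xy=\tfrac12\big(\alpha_t^2-G(\alpha)^2\big).
\end{equation}
The outgoing exact orbits are $y=v=0$, and the incoming ones are $x=v=0$. The quantity $h$ is the energy of the fundamental mode, measured from the top of the barrier.

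Since $\En$ is conserved and $L$ is invertible, $\mathrm D\En(w_i)=0$ and the Hessian of $\En$ is invariant under $e^{Lt}$. The Hessian therefore has no cross terms between the fundamental mode and the overtones, and to second order
\begin{equation}
\En=\nu_ih+Q_i(v),
\end{equation}
with $Q_i$ an invariant quadratic form. At $\mu=0$, equation~\eqref{eq:En0} below gives $\nu_i=3/5$. It also shows that, on the first overtone, $Q_i=c\,(f_t^2+\Omega_1^2(a_i)f^2)$, with the same $c>0$ for both stars. For small $\mu$ we can thus describe the first overtone by a complex amplitude $Z$, which rotates at the overtone frequency and satisfies $Q_i=|Z|^2$.

Let $\omega$ be the frequency of the first overtone of $w_1$, and $\psi$ its eigenfunction, normalized by $Q_1(0,\psi)=1$. Our initial data are
\begin{equation}\label{eq:data}
a=a_1,\qquad a_t=-P\,(\kappa+\psi),\qquad\kappa>0 .
\end{equation}
They are asymptotically flat and contain no trapped surfaces. The amplitude of their unstable mode is $x=-\kappa P$, so that linear theory predicts a single transition at $P^\star=0$.

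\section{Results}\label{sec:results}

We say that a star \emph{collapses} if the solution remains classical until its surface has entered the region $R<2M$, so that a black hole of mass $M$ has formed. It \emph{disperses} if the solution is classical for all $t>0$, its density decays as $t^{-3}$, and no black hole forms. A \emph{traversal} is a passage from near one of $w_1,w_2$ to near the other. The \emph{escape time} $\tau$ is the first $t$ at which the surface radius leaves the interval $(1/2,2)$.

\begin{theorem}
Fix a sufficiently small $d>0$ and an integer $J\ge2$. There is $\kappa_0>0$ such that, for every sufficiently small $\mu>0$, the data~\eqref{eq:data} have the following properties.
\begin{enumerate}
\item[(i)] For each $\kappa>0$ and all small $P>0$ the star collapses, with $M=\mu+O(P^2)$ and
\begin{equation}\label{eq:super}
\tau=-\gamma_1\ln P+\mathrm{const}+o(1).
\end{equation}
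\item[(ii)] There are constants $c_0$ and $c_1>|c_0|$, and for each $\kappa>0$ a phase $c_2$, for which
\begin{equation}\label{eq:D}
\mathcal D(P)=\tfrac12\nu_1\kappa^2+c_0+c_1\cos\big(2\omega\gamma_1\ln|P|+c_2\big)
\end{equation}
decides the outcome of the first traversal. Given $c>0$, let $P<0$ be small enough. If $\mathcal D\le-c$, the star is turned back at $w_2$. If $\mathcal D\ge c$, it disperses, and
\begin{equation}\label{eq:sub}
\tau=-(\gamma_1+2\gamma_2)\ln|P|-\gamma_2\ln\mathcal D(P)+\mathrm{const}+o(1).
\end{equation}
\item[(iii)] Let $\kappa=\kappa_0$ and $1\le\ell\le J$. There are infinitely many disjoint intervals of negative $P$, accumulating at $0$, on which the star makes exactly $\ell$ traversals. It then disperses if $\ell$ is odd and collapses if $\ell$ is even. The same holds for the data $w_1-Pq$, for all $q$ in a neighbourhood of $q_0=(0,\kappa_0+\psi)$ in $X^9$.
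\end{enumerate}
\end{theorem}

\begin{corollary}
No function $\Theta$ on a neighbourhood of $w_1$ in $X^9$, with a nonzero derivative at $w_1$, satisfies $\Theta\ge0$ on collapsing data and $\Theta\le0$ on dispersing data.
\end{corollary}

Indeed, (iii) would force $\Theta(w_1)=0$ and $\mathrm D\Theta(w_1)q=0$ for an open set of $q$. The rest of this section proves the theorem.

\subsection{Nearly-critical solutions}

Near $w_i$ put $\varrho=|x|+|y|$ and $e=\varrho+\|v\|_9$. In appendix~\ref{app:B} we prove that, for small $e$ and uniformly in small $\mu$,
\begin{gather}
\En=\nu_ih+Q_i(v)+O\big(\varrho|h|+\varrho^2\|v\|_7+e\|v\|_7^2\big),\label{eq:mass}\\
|x_t-g'(\alpha)x|+|y_t+g'(\alpha)y|+\|v_t-Lv\|_7\le C\big(|h|+e\|v\|_9\big),\label{eq:xy}\\
|\mathrm d\mathcal N_k/\mathrm dt|\le C\big(e\,\mathcal N_k+|\En|\big),\qquad k=7,9,\label{eq:energy}
\end{gather}
where $\mathcal N_k$ is comparable to $\|v\|_k$. As in the analysis of ground states by Nakanishi and Schlag~\cite{NS}, the conserved energy will control the hyperbolic coordinates. Fix a small $\delta>0$.

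\begin{lemma}\label{lem:pass}
Given $C_0$, let $\eps$ be small, and suppose that at some time
\[
\eps/C_0\le|x|\le\delta,\qquad|y|+\|v\|_9\le C_0\eps,\qquad|\En|\le C_0\eps^2 .
\]
Then $|x|$ increases, and the solution exists in both time directions while $\eps/C_0\le|x|\le\delta$. On this interval $|y|+\|v\|_9\le C\eps$ and
\begin{equation}\label{eq:free}
\|e^{-Lt}v(t)-e^{-Lt'}v(t')\|_7\le C\eps\,|x(t')|\qquad(t<t').
\end{equation}
The time from $|x|=x_0=O(\eps)$ to $|x|=\delta$ is $\gamma_i\ln(1/x_0)+\mathrm{const}+o(1)$, with a constant depending on the sign of $x$. All estimates are uniform in $\mu$. They also hold with $x$ and $y$ exchanged and time reversed.
\end{lemma}

\begin{proof}
Assume provisionally that $|y|+\|v\|_9\le C_1\eps$. The right-hand side of~\eqref{eq:xy} is then $O(\eps|x|)$, and so
\begin{equation}\label{eq:lnx}
(\ln|x|)_t=g'\big(\alpha(x,0)\big)+O(\eps)\ge1/(2\gamma_i),
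\end{equation}
where $\alpha(x,0)$ is the value of $\alpha$ at $y=0$. Hence the interval has length $O(\ln(1/\eps))$, and $\int|x|\,\mathrm dt\le2\gamma_i\delta$.

Gronwall's inequality in~\eqref{eq:energy} now gives $\|v\|_9\le C_2\eps$, where $C_2$ is independent of $C_1$ for small $\eps$. From~\eqref{eq:mass},
\[
|y|=2|h|/|x|\le C\big(|\En|+\varrho^2\|v\|_9+\|v\|_9^2\big)/|x|\le C_3\eps ,
\]
with $C_3$ also independent of $C_1$. Taking $C_1>C_0+C_2+C_3$ closes the continuity argument. Duhamel's formula and~\eqref{eq:xy} give~\eqref{eq:free}. Integrating~\eqref{eq:lnx} gives the elapsed time, with error $O(\eps\ln(1/\eps))$.
\end{proof}

We call a state at time $t_0$ a \emph{launch} if $\|w-w_i\|_9\le C_0\eps$ and $|x|\ge\eps/C_0$. By lemma~\ref{lem:pass} and~\eqref{eq:stab}, the solution then follows, to within $O(\eps)$, the outgoing exact orbit selected by the sign of $x$.

Suppose that this orbit leads to the other star $w_{i'}$. The mean of $a$ on $\mathbb S^6$ crosses the value $1$ transversally at a time $t_c$. The time-reversed lemma~\ref{lem:pass} then carries the solution to the time $t_1$ at which $|y|=\eps$, and $\|w(t_1)-w_{i'}\|_9=O(\eps)$. We have
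\begin{equation}\label{eq:times}
t_c-t_0=\gamma_i\ln\frac1{|x(t_0)|}+\mathrm{const}+o(1),\qquad
t_1-t_c=\gamma_{i'}\ln\frac1\eps+\mathrm{const}+o(1).
\end{equation}
Using at each end the operator $L$ of the corresponding star, define
\begin{equation}
v^{\rm in}=\eps^{-1}e^{L(t_c-t_0)}v(t_0),\qquad v^{\rm out}=\eps^{-1}e^{L(t_c-t_1)}v(t_1).
\end{equation}
Both are bounded in $X^9$. By~\eqref{eq:mass}, at time $t_1$,
\begin{equation}\label{eq:balance}
\nu_{i'}\,h/\eps^2=\En/\eps^2-Q_{i'}(v^{\rm out})+O(\eps).
\end{equation}

If $|h|/\eps^2$ is bounded away from zero, the state at $t_1$ is a new launch, with $|x|=2|h|/\eps$. For $h>0$, $x$ has the sign of $y$ and the star passes over the barrier. For $h<0$ it is turned back. In either case, the time from $t_c$ to the escape or to the next crossing is
\begin{equation}\label{eq:delay}
\gamma_{i'}\ln(1/|h|)+\mathrm{const}+o(1).
\end{equation}

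\subsection{Energy exchange with the first overtone}

By~\eqref{eq:balance}, the outcome depends on how much energy the overtones gain during a traversal.

\begin{lemma}\label{lem:scat}
Consider a sequence of traversals in one direction, with fixed $C_0$, $\eps\to0$ and $\mu\to\mu_*\ge0$. Suppose that $v^{\rm in}$ converges in $X^7$ to a first overtone $Z$. Then $v^{\rm out}$ converges in $X^7$ to a limit $\mathcal S_{\mu_*}Z$, which is real-linear in $Z$. The map $\mathcal S_0$ takes first overtones to first overtones, and is the scattering map of~\eqref{eq:newt} with $j=1$. Moreover $\mathcal S_\mu\to\mathcal S_0$ as $\mu\to0$.
\end{lemma}

\begin{proof}
Normalize the connecting orbit by $\bar a(0)=1$. By~\eqref{eq:stab} and~\eqref{eq:wave}, the functions $[w(t_c+t)-\bar w(t)]/\eps$ are locally bounded in $X^9$, and their time derivatives in $X^8$. Along a subsequence they converge in $X^7$ to a solution $\zeta$ of the equation linearized about $\bar w$, and $v^{\rm out}$ converges to some $Z'$. The limit $\zeta$ is locally bounded in $X^9$, and $\mathrm D\En(\bar w)\zeta=0$ because $\En=O(\eps^2)$. By~\eqref{eq:free}, its overtone part $v_\zeta$ satisfies
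\[
\lim_{t\to-\infty}\|v_\zeta(t)-e^{Lt}Z\|_7=0,\qquad \lim_{t\to+\infty}\|v_\zeta(t)-e^{Lt}Z'\|_7=0 .
\]
The triples $(\zeta,Z,Z')$ with these properties form a linear space. We claim that $Z=0$ implies $Z'=0$.

Take $t'<t$, both sufficiently negative. Apply~\eqref{eq:energy} with $k=7$ to the solution with data $\bar w(t')+\eps\zeta(t')$, for which $\En=O(\eps^2)$. Dividing by $\eps$ and letting $\eps\to0$ gives $\|v_\zeta(t)\|_7\le C\|v_\zeta(t')\|_7$. The constant is independent of $t'$, since $\varrho$ is integrable along $\bar w$ near $t=-\infty$. Letting $t'\to-\infty$, we find $v_\zeta(t)=0$. The condition $\mathrm D\En(\bar w)\zeta=0$ then makes $\zeta(t)$ tangent to the orbit. By uniqueness $\zeta$ is a multiple of $\bar w_t$ at all times, and so $Z'=0$.

Thus $Z'$ is a linear function of $Z$, and the whole sequence converges. Every $Z$ occurs: take the launch $w_i+\eps(0,\pm1)+\eps e^{-L\hat t}Z$, where $\hat t$ is the value of $t_c-t_0$ predicted by~\eqref{eq:times}. At $\mu_*=0$ the harmonics of $\zeta$ decouple according to~\eqref{eq:newt}, which identifies $\mathcal S_0$. The last statement follows by taking diagonal sequences.
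\end{proof}

We can write $\mathcal S_0Z=\beta_1Z+\beta_2\bar Z$. Conservation of the Wronskian gives $|\beta_1|^2-|\beta_2|^2=\Omega_1(a_{i'})/\Omega_1(a_i)$. Along the connecting orbit $\xi_t=\pm a^{-2}\cos\xi$, so that $\cos\xi\to\operatorname{sech}t$ as $d\to0$. In the same limit $(GG')'\to-\cos2\xi$ and $2\Pi/a-\Pi'\to4+\cos2\xi$. Equation~\eqref{eq:newt} with $j=1$ thus tends to
\begin{equation}
f_{tt}+\big(6+\tfrac{20}3\operatorname{sech}^2t\big)f=0 .
\end{equation}
The coefficient approaches its values at $t=\pm\infty$ exponentially and uniformly in $d$, so $\beta_1$ and $\beta_2$ converge as well. For the potential $U_0\operatorname{sech}^2t$ and wave number $k$, the ratio of reflection to transmission probability is $\cos^2(\frac\pi2\sqrt{1+4U_0})/\sinh^2\pi k$~\cite[\S25]{LL}. Hence
\begin{equation}\label{eq:beta}
|\beta_1|^2-|\beta_2|^2\to1,\qquad
|\beta_2|\to\frac{|\cos(\frac\pi2\sqrt{83/3})|}{\sinh(\sqrt6\,\pi)}>0 .
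\end{equation}

We now fix $d$ so small that $0<|\beta_1|-|\beta_2|<1<|\beta_1|+|\beta_2|$ for both directions. Then there is $\eta\in(0,1/4)$ such that, as $\arg Z$ covers any closed interval of length $\pi$,
\begin{equation}\label{eq:gain}
\max\frac{|\mathcal S_0Z|^2}{|Z|^2}\ge1+4\eta,\qquad
\min\frac{|\mathcal S_0Z|^2}{|Z|^2}\le1-4\eta .
\end{equation}
The overtone therefore gains or loses energy according to its phase.

\subsection{Final states}

\begin{lemma}\label{lem:final}
Fix a small $\mu>0$. For small $\eps$, a launch from $w_1$ with $x<0$ collapses, and a launch from $w_2$ with $x>0$ disperses.
\end{lemma}

\begin{proof}
In the first case the exact orbit reaches $\bar a=\mu$ in a finite time after $|x|=\delta$, and is regular up to then. By~\eqref{eq:stab}, the perturbed surface reaches $R=\mu+O(\eps)<2M$ with $U<0$. It is then trapped and lies inside the horizon of the Schwarzschild exterior.

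In the second case~\eqref{eq:stab} carries the solution to any prescribed large radius with an error $O(\eps)$. We show in appendix~\ref{app:C} that it then exists for all time and disperses.
\end{proof}

\subsection{On the scaling laws and the windows}

Take $\eps=|P|$. The data~\eqref{eq:data} are a launch from $w_1$, with $x=-\kappa P$ and
\begin{equation}
\En/\eps^2=\tfrac12\nu_1\kappa^2+1+O(\eps).
\end{equation}
For $P>0$, lemmas~\ref{lem:pass} and~\ref{lem:final} prove part (i).

For $P<0$ the star traverses to $w_2$. Here $v^{\rm in}$ is a first overtone $Z$ with $|Z|=1$, and by~\eqref{eq:times}
\[
\arg Z=\omega t_c+\mathrm{const}=-\omega\gamma_1\ln|P|+\mathrm{const}+o(1).
\]
The function $1-Q_2(\mathcal S_\mu Z)$ is the restriction of a quadratic form to the unit circle, so it equals $c_0+c_1\cos(2\arg Z+\mathrm{const})$ with $c_1\ge0$. For small $\mu$ it takes both signs, by~\eqref{eq:gain}, and therefore $c_1>|c_0|$. Lemma~\ref{lem:scat} and~\eqref{eq:balance} give
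\begin{equation}
\nu_2\,h=P^2\,\big[\mathcal D(P)+o(1)\big].
\end{equation}
Together with~\eqref{eq:times}, \eqref{eq:delay} and lemma~\ref{lem:final}, this proves part (ii).

For part (iii), choose $\kappa_0>0$ with $\frac3{10}\kappa_0^2<\eta/2$. From now on $o(1)$ denotes a quantity that vanishes as $(\mu,P,\|q-q_0\|_9)\to0$, and all constants are independent of these three parameters. Put $E=\En/\eps^2=1+\frac3{10}\kappa_0^2+o(1)$. We call a compact interval $I$ of negative $P$ an \emph{$\ell$-sweep} if the following hold on $I$.
\begin{enumerate}
\item[(a)] The star makes at least $\ell$ traversals. The launch constants $C_0$, and the variation of $\ln\eps$ on $I$, have bounds depending only on $\ell$.
\item[(b)] In the $\ell$-th traversal, $v^{\rm in}$ is within $o(1)$ in $X^7$ of its first-overtone part $Z$, and $\big|E-|Z|^2\big|\le\eta|Z|^2$.
\item[(c)] The range of a continuous branch of $\arg Z$ has length $\pi$.
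\end{enumerate}
All these quantities are continuous in $P$, by lemma~\ref{lem:wave} and the transversality of the crossings. In the first traversal $|Z|=1+o(1)$, and $\arg Z$ grows like $-\omega\gamma_1\ln|P|$. There are thus infinitely many disjoint $1$-sweeps accumulating at $0$.

Let $I$ be an $\ell$-sweep. Lemma~\ref{lem:scat} with $\mu_*=0$ gives, by compactness, $v^{\rm out}=\mathcal S_0Z+o(1)$ uniformly on $I$. Equation~\eqref{eq:balance} becomes
\[
\hat h:=\nu_{i'}h/\eps^2=E-|\mathcal S_0Z|^2+o(1).
\]
By (b), (c) and~\eqref{eq:gain}, the continuous function $\hat h$ takes values above $2\eta$ and below $-2\eta$ on $I$. On a subinterval where $\hat h>\eta$, the star passes over the barrier after exactly $\ell$ traversals. The barrier is $w_2$ for odd $\ell$ and $w_1$ for even $\ell$, so lemma~\ref{lem:final} gives the stated outcome.

It remains to find an $(\ell+1)$-sweep in $I$. For a small constant $c>0$, choose a subinterval $I'$ on which the range of $-\hat h$ is exactly $[c,\eta/2]$. On $I'$ the star is turned back, and (a) holds for the next traversal. The new incoming state is $e^{LT}v^{\rm out}$, where $T$ is the time between the two crossings. By lemma~\ref{lem:modes} it is within $o(1)$ of its first-overtone part $Z_{\rm new}$. Since $|Z_{\rm new}|^2=E-\hat h+o(1)$, (b) holds too.

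The phase of $Z_{\rm new}$ is that of $\mathcal S_0Z$, plus $T$ times the overtone frequency, plus $o(1)$. The first term varies by at most $\pi$ on $I$, because $\mathcal S_0$ is linear and invertible. By~\eqref{eq:delay} and (a), $T$ varies on $I'$ by at least $\gamma_{i'}\ln(1/c)-C$, with $C$ independent of $c$. For small $c$ the phase therefore varies by more than $\pi$, and a subinterval of $I'$ satisfies (c).

Only $J$ such steps are needed. We may therefore fix $\mu$ and the neighbourhood of $q_0$ so small that all of them work for every sufficiently small $|P|$. This completes the proof of the theorem. \qed

\section{Conclusions}\label{sec:concl}

We have studied perturbations of a TOV star with one unstable radial mode, and followed them to black-hole formation or dispersal. Supercritical solutions show the expected type-I behaviour, with a mass gap and a logarithmic lifetime. Subcritical solutions meet a second barrier, where their fate depends on the energy they have exchanged with an overtone. The exchange is set by the phase of the overtone, which advances by $\omega$ times the lifetime and is therefore linear in $\ln|P|$.

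Equations~\eqref{eq:D} and~\eqref{eq:sub} describe two regimes. When $\kappa$ is large, $\mathcal D$ is positive and the escape time has a bounded, nearly sinusoidal modulation, of the form fitted to the lifetimes in~\cite{KRR}. When $\kappa$ is small, $\mathcal D$ changes sign and the modulation breaks the subcritical range into windows. Their pattern repeats asymptotically under $P\mapsto e^{-\pi/(\omega\gamma_1)}P$, and this factor tends to $e^{-\pi/\sqrt6}\simeq0.28$ as $\mu,d\to0$. For $\kappa=\kappa_0$, black holes form at subcritical values arbitrarily close to $P^\star$, so that a bisection search need not converge to $P^\star$.

Several limits should be kept in mind. The two barriers are tuned to the same height, and the energy exchange~\eqref{eq:beta} is weak. The entropy of our stars decreases outwards, so spherical symmetry is essential. We do not classify the parameter values between the windows, and for a given $\mu$ we control only finitely many generations of windows. Finally, our escape time is not the observable measured in~\cite{KRR}, and we do not derive the coefficients fitted there. Whether windows survive the shock heating of a real collision remains open.

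\appendix

\section{The reduced equation}\label{app:A}

\paragraph{Radial integrals.} For $k\ge4$, $H^k$ is an algebra. The map $f\mapsto\int_z^1f\,\mathrm dz'$ takes $H^k$ to $H^{k+1}$, since its gradient is $-f\nabla z$. Define
\begin{equation}\label{eq:Av}
\Av f(z)=3\int_0^1f(u^2z)\,u^2\,\mathrm du,\qquad\text{so that}\qquad(2z\partial_z+3)\Av f=3f .
\end{equation}
This operator is bounded on $H^k$. Near the centre this follows from Minkowski's inequality, since dilation by $u$ in $\mathbb R^3$ costs at most $u^{-3/2}$. Elsewhere $\Av f$ is an integral of the previous kind.

If $\varphi$ is a smooth function of finitely many averages $\Av f$ with $f\in H^k$, then
\begin{equation}\label{eq:smooth}
z\varphi\in H^{k+1}.
\end{equation}
Indeed its gradient $(\varphi+z\varphi_z)\nabla z$ lies in $H^k$ by~\eqref{eq:Av}.

\paragraph{Constraints.} Let $w\in X^k$, $k\ge6$. At fixed $\sigma$ we have $\mathrm dp/(\rho+p)=\mathrm d\ln[(\rho+p)/n]$. Hence
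\[
N=\frac n{\rho+p}\exp\int_z^1k_0(a,z')\,\mathrm dz'
\]
for a smooth function $k_0$. Thus $N\in H^k$ depends only on $a$, and $\theta\in H^{k-1}$ is a positive multiple of $a_t$. With $S=(R/r)^3$ and $H=U/R$, the other constraints read
\begin{gather}
S=\Av(WY^{-3}),\qquad H=\frac{\Av(\theta WY^{-3})}{3S},\qquad\frac m{R^3}=\frac{\Av(a^{-3}WY^{-3})}S,\label{eq:SH}\\
W^2=1+\mu zS^{2/3}\big(H^2-2m/R^3\big).\label{eq:W}
\end{gather}
This is a fixed-point equation for $W\in H^{k-1}$. By~\eqref{eq:smooth}, its linearization is the identity plus a compact operator. An element $f$ of the kernel obeys $|f(r)|\le C\int_0^r|f|$, and so vanishes. The implicit function theorem gives $W$ as a smooth function of $(w,\mu)$ near the exact solutions. By~\eqref{eq:smooth}, $W$ and then $S$ are in fact smooth maps into $H^k$.

\paragraph{Evolution.} The Raychaudhuri equation is
\begin{equation}\label{eq:ray}
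\frac{\theta_t}N+\frac{\theta^2}3+\frac23(\theta-3H)^2=-(\hat\rho+3\hat p)+\frac{\Delta_3N}{\mu N},
\end{equation}
where the Laplacian of the spatial metric is
\begin{equation}\label{eq:lap}
\Delta_3N=Y^3(4z\partial_z+6)\big(S^{4/3}Y^3N_z\big).
\end{equation}
The pressure is $(1-z)$ times a smooth function of $(a,z)$, and $Y^3/(\rho+p)$ is independent of $a$ at $z=1$. Therefore
\[
\mu^{-1}Y^3N_z=N\big[(1-z)k_1(a,z)\,a_z+k_2(a,z)\big],
\]
where $k_1>0$ and $k_2$ are smooth up to $\mu=0$, and $\partial_ak_2=-k_1$ at $z=1$. This last identity makes the terms in $a_{zz}$ and $a_z$ combine into $\Delta a$:
\[
\mu^{-1}\Delta_3N=NY^3S^{4/3}k_1\,\Delta a+\dots
\]
The omitted terms are smooth functions of $z,a,N,S$, of $zS_z=\frac32(WY^{-3}-S)$, and of the products $|\nabla a|^2$, $\nabla z\cdot\nabla a$ and $\nabla S\cdot\nabla a$ on $\mathbb S^6$. All of them lie in $H^{k-1}$. Solving~\eqref{eq:ray} for $a_{tt}$ gives~\eqref{eq:wave}.

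Conversely, let $a$ solve~\eqref{eq:wave}, and denote the right-hand sides of~\eqref{eq:evo} by $\dot R,\dot m,\dot U$. They induce the variations $\dot B=N(\theta-2H)B$ and $\dot W=UN_r/B$. Using~\eqref{eq:con1}, \eqref{eq:con2} and $\hat\rho_t=-N\theta(\hat\rho+\hat p)$, one finds
\begin{gather*}
\dot R_r=\dot WB+W\dot B,\qquad \dot m_r=\hat\rho_tR^2R_r+\hat\rho\,(R^2\dot R)_r,\\
(2RU\dot R+R^2\dot U)_r-\theta\,(R^2\dot R)_r=R^2R_r\Big[\frac{\Delta_3N}\mu-N\big(\hat\rho+3\hat p+\theta^2-4H\theta+6H^2\big)\Big].
\end{gather*}
The bracket equals $\theta_t$ by~\eqref{eq:ray}. Thus $(\dot R,\dot m,\dot U)$ and $(R_t,m_t,U_t)$ are both regular solutions of the time-differentiated constraints. They coincide by the uniqueness shown above, which proves~\eqref{eq:evo}.

Equation~\eqref{eq:wave} is a quasilinear wave equation on a compact manifold. For $k=7,9$ let $\Lambda^2=1-\Delta$ and use the energy
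\[
\int\big(|\Lambda^{k-1}a_t|^2+A\,|\nabla\Lambda^{k-1}a|^2+a^2\big).
\]
Since $k-1>4$, the commutator $[\Lambda^{k-1},A]$ maps $H^{k-2}$ to $L^2$. Also $A_t$ is bounded, because $A$ is smooth on $X^{k-1}$. The usual iteration~\cite{HKM}, bounded in $X^9$ and contracting in $X^7$, gives existence, uniqueness and continuous dependence. As $\Delta\bar a=0$, we have $(a-\bar a)_{tt}=A\Delta(a-\bar a)+F[w]-F[\bar w]$, and the same energy gives~\eqref{eq:stab}. This proves lemma~\ref{lem:wave}.

\paragraph{The limit $\mu=0$.} Here $N=W=1$, $Y=1/a$ and $S=\Av(a^3)$, and~\eqref{eq:ray} becomes
\[
a_{tt}+2a\Big(\frac{a_t}a-H\Big)^2=-\frac1{a^2}-\frac1{3a^2}(2z\partial_z+3)\Big[S^{4/3}\,\partial_z\frac{(1-z)\Pi(a)}{a^2}\Big].
\]
We linearize about $\bar a$, using~\eqref{eq:Av} and $(2z\partial_z+3)\partial_z[(1-z)f]=\frac12\Delta f-3f$. The result is $f_{tt}=(GG')'f+\frac16(2\Pi/a-\Pi')\Delta f$, which is~\eqref{eq:newt}.

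Finally, $m|_{r=1}=\Av[W(1-\sigma b)^{-3}](1)$. This shows that $\En$ is smooth at $\mu=0$, where
\begin{equation}\label{eq:En0}
\En=\Av\Big[\tfrac12zS^{2/3}H^2-zS^{-1/3}-\tfrac34(1-z)\big(G(a)^2-2/a\big)\Big](1).
\end{equation}
For $w$ independent of $z$ this equals $\frac35h$. Its second-order kinetic part at either star is $\frac12\Av[z(\Av a_t)^2](1)$.

\section{Radial modes and energy estimates}\label{app:B}

\paragraph{Proof of lemma~\ref{lem:modes}.} We linearize~\eqref{eq:ray} at $w_i$. The operator $4z\partial_z+6$ in~\eqref{eq:lap} turns the variation $\delta S$ into a multiple of $\delta(WY^{-3})$ plus a multiple of $z\,\delta S$, by~\eqref{eq:Av}. The nonlocal terms $\delta W$ and $z\,\delta S$ gain one derivative, by~\eqref{eq:smooth}, and the lapse enters only through the local quantity $N_z/N$. Thus $\mathcal L=\mathcal L_0+\mathcal B$, where
\[
\mathcal L_0=-A[w_i]\Delta+k_3(z)\nabla z\cdot\nabla+k_4(z),\qquad\mathcal B:H^k\to H^{k+1}.
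\]
At $\mu=0$ we have $\mathcal B=0$ and $k_3=0$, and $A[w_i]$ and $k_4$ are constants. In particular $\mathcal B=O(\mu)$.

The operator $\mathcal L_0$ is self-adjoint for a smooth positive weight. Put $z=\sin^2\vartheta$, and replace $\vartheta$ by the multiple of $\int_0^\vartheta A^{-1/2}\mathrm d\vartheta'$ that has range $[0,\pi/2]$. This is a smooth change of coordinates on $\mathbb S^6$. After conjugation by a positive function, $\mathcal L_0$ becomes a constant multiple of $-\Delta$ plus a potential that is constant up to $O(\mu)$. By the min--max principle, its eigenvalues $l_j$ have gaps at least $c\,(j+1)$.

We now use Friedrichs' method of similar operators~\cite{Fri}. In the orthonormal eigenbasis of $\mathcal L_0$ we seek $\mathcal T=1+K$, with $K$ off-diagonal, and a diagonal $\mathcal M$ such that $\mathcal L\mathcal T=\mathcal T(\mathcal L_0+\mathcal M)$. This is equivalent to
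\[
\mathcal M_{jj}=(\mathcal B+\mathcal BK)_{jj},\qquad
K_{jj'}=\frac{(K\mathcal M-\mathcal B-\mathcal BK)_{jj'}}{l_j-l_{j'}}\quad(j\ne j').
\]
Since the inverse gaps are square summable, division of the off-diagonal entries by $l_j-l_{j'}$ sends bounded matrices to Hilbert--Schmidt ones. It also commutes with the diagonal weights that define $H^k$. For small $\mu$ the system is therefore a contraction among operators bounded from $H^k$ to $H^{k+1}$ for $5\le k\le9$, and $K,\mathcal M=O(\mu)$.

The eigenvalues of $\mathcal L$ are thus $l_j+\mathcal M_{jj}$. They are real and simple, and hence continuous in $\mu$. At $\mu=0$ they equal $\Omega_j^2(a_i)$, which tends to $j(2j+5)-1$ as $d\to0$. Only the first is negative. Differentiating $F[(\alpha,G(\alpha))]=GG'(\alpha)$ at $a_i$, and using that $F$ is even in $a_t$, gives $\mathcal L1=-\gamma_i^{-2}$. The diagonal form shows that the overtone flow is bounded. \qed

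\paragraph{Proof of~\eqref{eq:mass}--\eqref{eq:energy}.} We use one observation three times. A smooth function of $(x,y,v)$ that vanishes on the exact orbits vanishes on both axes of the plane $v=0$, and is therefore divisible by $h$ on that plane.

Applied to $\En$, this gives $\En|_{v=0}=h\,[\nu_i+O(\varrho)]$. The $v$-derivative of $\En$ on the plane is $O(\varrho^2)$, because the Hessian has no cross terms. Taylor's formula gives~\eqref{eq:mass}, and hence $|h|\le C(|\En|+e\|v\|_7)$.

Next, $\alpha_{tt}-gg'(\alpha)$ and $v_t-Lv$ are smooth on $X^9$, with values in $\mathbb R$ and $X^7$. They vanish on the exact orbits, and their derivatives vanish at $w_i$. They are therefore $O(|h|+e\|v\|_9)$, which gives~\eqref{eq:xy}.

For~\eqref{eq:energy}, put $a-a_i=\mathcal Tu$ and $\tilde A=A-A[w_i]$. Since $K$ and $\mathcal T^{-1}-1$ gain one derivative,
\[
u_{tt}=-(\mathcal L_0+\mathcal M)u+\tilde A\,\Delta u+\tilde F,
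\]
where $\tilde F:X^k\to H^{k-1}$ is smooth and vanishes to second order, for $k=7,9$. Let $\mathcal P$ be the orthogonal projection off the lowest eigenfunction of $\mathcal L_0$, which is smooth. Then $\tilde v=\mathcal Pu$ obeys
\[
\tilde v_{tt}=-(\mathcal L_0+\mathcal M)\tilde v+\mathcal P(\tilde A\,\Delta\tilde v)+f,\qquad\|f\|_{H^{k-1}}\le C\big(|h|+e\|v\|_k\big),
\]
by the same observation. With $\Lambda^2=\mathcal L_0+\mathrm{const}>0$ and $\phi=\Lambda^{k-1}\tilde v$, define in the weighted $L^2$ space
\[
\mathcal N_k^2=(\phi_t,\phi_t)+\big((\mathcal L_0+\mathcal M)\phi,\phi\big)+(\tilde A\nabla\phi,\nabla\phi).
\]
This is comparable to $\|v\|_k^2$. On differentiating it, the linear terms cancel exactly, and the top-order term in $\tilde A$ cancels after an integration by parts. The remaining terms contain $\tilde A_t$, $\nabla\tilde A$, the commutator $[\Lambda^{k-1},\tilde A\Delta]$ or $f$. They are bounded by $C(e\mathcal N_k+|h|)\mathcal N_k$, and~\eqref{eq:energy} follows. \qed

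\section{Stability of the expanding solution}\label{app:C}

As in~\cite{HJ}, we use the expansion itself to control perturbations. For large $a$, $b$ is a smooth function of $1/a$, and $G^2=G_\infty^2-d/a$ with $G_\infty\neq0$. Hence $\bar a$ grows linearly. Put
\[
s=\bar a^{-1/2},\qquad a=\bar a\,u,\qquad u_t=s^3\varpi .
\]
Below, $O(s^j)$ means $s^j$ times a smooth map of $(s,u,\varpi)$, defined near $(0,1,0)$ in $\mathbb R\times X^k$, with values in $H^{k-1}$.

We have $p/\rho=O(s^2)$ and $N=1+O(s^2)$, and so
\[
\theta=3\,\frac{a_t}a\,[1+O(s^2)],\qquad\frac{a_t}a=s^2\Big(\bar a_t+\frac{s\varpi}u\Big).
\]
In the variables $s^{-2}Y$, $s^6S$, $s^{-2}\theta$ and $s^{-2}H$, the constraints~\eqref{eq:SH}--\eqref{eq:W} are regular at $s=0$. They involve $\varpi$ only through $s\varpi$, and are solved as in appendix~\ref{app:A}.

Since $3H$ is a weighted average of $\theta$, the part of $\theta$ that is independent of $z$ cancels in $\theta-3H$, which is thus $O(s^3)$. The factor $1+O(s^2)$ in $\theta$ depends only on $(s,u)$, and its time derivative is $O(s^4)$. The left-hand side of~\eqref{eq:ray} is therefore $3(a_{tt}/a)[1+O(s^2)]+O(s^6)$. The right-hand side is $O(s^6)$ plus $s^6\Delta u$ times a coefficient that remains positive at $s=0$. Using
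\[
a_{tt}=s\,\varpi_t+\tfrac12s^3\bar a_t\varpi+\tfrac12d\,s^4u ,
\]
we obtain
\begin{equation}
u_t=s^3\varpi,\qquad\varpi_t=-\tfrac12s^2\bar a_t\,\varpi+s^3\big(\hat A\,\Delta u+\hat F\big).
\end{equation}
Here $\hat A>0$ and $\hat F$ are smooth up to $s=0$, and $\hat F=0$ at $(u,\varpi)=(1,0)$. Moreover $\hat A_t=O(s^3)$ in $L^\infty$, because $\hat A$ depends on $\varpi$ only through $s\varpi$.

With $\Lambda^2=1-\Delta$, let
\[
\mathcal N^2=\int\big(|\Lambda^8\varpi|^2+\hat A\,|\nabla\Lambda^8u|^2+(u-1)^2\big).
\]
The term in $\bar a_t$ has a favourable sign, so $\mathcal N_t\le Cs^3\mathcal N$ while $\mathcal N$ is small. Since $s^3\sim t^{-3/2}$ is integrable, $\mathcal N$ remains $O(\eps)$ for all time.

The solution is therefore global and $\rho\sim t^{-3}$, with $B$ comparable to $\bar a$ and $N$ comparable to $1$. As $\int\mathrm dt/\bar a$ diverges, every outgoing radial light ray reaches the surface. The surface stays outside $R=2M$, so the ray escapes to infinity and no black hole forms. \qed

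\end{document}
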